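# Fukaya categories of closed surfaces with coefficients in a perverse schober

Claude

*Autonomous unpublished manuscript*

**Abstract.** A perverse schober on a surface with boundary has a Fukaya category, glued from relative S-constructions along a spanning graph. We extend this theory to closed surfaces. In genus at least $2$ we associate a Fukaya category to every schober, with arbitrary singularities and monodromy. It is smooth, proper or Calabi–Yau if the schober is, and its localizing invariants are the hypercohomology of the decategorified schober. In every positive genus we construct a deformation of the Fukaya category of the punctured surface which fills in the puncture. On the sphere, the class governing such a deformation need not exist.

## Introduction

Perverse schobers were proposed in [KS], following an idea of Kontsevich, as coefficients for Fukaya categories. A schober $\mathfrak S$ on a surface $X$ categorifies a perverse sheaf, and the Fukaya category with coefficients in $\mathfrak S$ should categorify its hypercohomology. The local theory is developed in [DKSS]: a disc with $m$ stops and one singular point, given by a spherical functor $F$, has Fukaya category $S_{m-1}(F)$. If $X$ has boundary, these categories can be glued along a spanning graph [Ch1, CHQ]. The recent $A_\infty$-construction of [Ma] also assumes a boundary.

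Let now $X$ be a closed oriented surface of genus $g$. We cut it along a collection $\gamma$ of non-contractible curves into a surface with boundary $V$. The Fukaya category $\mathcal W(V)$ with coefficients in $\mathfrak S$ turns out to have a restriction functor to each side of $\gamma$, and we put
$$\operatorname{Fuk}(X;\mathfrak S)=\operatorname{Eq}\bigl(\mathcal W(V)\rightrightarrows\mathcal W(\gamma)\bigr).$$
Our results depend on the genus.

1. For $g\ge2$ this category is independent of the cuts (Theorem 1.4.1). It is smooth, proper or Calabi–Yau whenever $\mathfrak S$ is. For every localizing invariant $E$, such as K-theory or Hochschild homology,
$$E(\operatorname{Fuk}(X;\mathfrak S))\simeq\mathbb H(X;E(\mathfrak S)).$$
These statements form our main result, Theorem 2.1.1.
2. For $g\ge1$ the compactly supported Fukaya category of the punctured surface has a one-parameter deformation which fills in the puncture. Correspondingly, the wrapped category has a natural transformation $z\colon\mathrm{Id}\to[2]$ whose cones are compactly supported (Theorem 3.1.1).
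3. For $g=0$ there is a smooth and proper schober for which no such $z$ exists (Theorem 3.2.1).

For constant coefficients, gluing along closed curves was suggested by Seidel [Se]. It was established by Lee [Le] and Pascaleff–Sibilla [PS1] for punctured surfaces, and by Pascaleff–Sibilla [PS2] for closed ones; see also [AS]. We take the shape of our definition from these papers. There the category of the closed surface is supplied in advance by Floer theory. For an abstract schober no such category is given, so invariance and finiteness must be derived from the properties of spherical functors.

Deformations which fill in punctures were studied, for constant coefficients, in [LP, Hd, BK]. Coefficients in a fixed dg-category appear in [HKS], where the extension to schobers is stated as an expectation. We treat the filled point as one more singular point, an idea close to the weighted points of [Ma].

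We use the language of dualizable categories [Ef]. The reason is that the monodromy of a general schober need not fix any object, so there is no evident supply of compact objects. If $\mathfrak S$ is smooth and proper and is constant on one handle, then $\operatorname{Fuk}(X;\mathfrak S)$ is the derived category of a smooth and proper dg-algebra (Corollary 3.1.3).

We do not compare our categories with the Floer theory of symplectic fibrations. Independence of the cuts is proved up to equivalence, without higher coherence. On the torus we do not prove independence of the slope of $\gamma$. We leave open whether a Calabi–Yau structure removes the obstruction on the sphere.

There are three chapters. Chapter 1 constructs the category. In §1.1 we isolate the properties of the relative S-construction that we need, and in §1.2 we deduce a formula for morphisms on the universal cover which underlies the later proofs. The definition and its invariance occupy §§1.3–1.4. Chapter 2 proves the main result. Chapter 3 treats the filling of a puncture, in positive genus in §3.1 and on the sphere in §3.2.

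## 1. Gluing along closed curves

### 1.1. Polygons

**Conventions.** Fix a field $k$ and a commutative dg $k$-algebra $R$. The main cases are $R=k$ and $R=k[u^{\pm1}]$ with $\deg u=2$. A *category* is an $R$-linear stable $\infty$-category, and $\operatorname{Hom}$ is the $R$-module of morphisms. Small categories are idempotent complete, and $\widehat{\mathcal A}=\operatorname{Ind}\mathcal A$. As in [DKSS], ${}^*f$ and $f^*$ are the left and right adjoints of $f$.

Functors between presentable categories preserve colimits. Such a functor $f$ is *strongly continuous* if $f^*$ preserves colimits, and a *localization* if in addition $f^*$ is fully faithful. We use two standard facts [GR, Ch. 1], [Ef].

- **(C1)** A colimit of presentable categories is the limit along the right adjoints. In particular, invariants and coinvariants of a group action agree. If the transition functors are strongly continuous, so are the structure functors $\iota_\alpha$, and $\mathrm{Id}=\operatorname{colim}\iota_\alpha\iota_\alpha^*$.
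- **(C2)** If $f,g$ are strongly continuous, so is $N\mapsto fNg^*$. Its right adjoint is $N\mapsto f^*Ng$.

A presentable category $\mathcal C$ is *dualizable* if it is a retract of a compactly generated one. It then has a trace $\operatorname{tr}\colon\operatorname{End}(\mathcal C)\to\operatorname{Mod}_R$. It is *smooth* if $\mathrm{Id}\in\operatorname{End}(\mathcal C)$ is compact, and *proper* if $\operatorname{tr}$ is strongly continuous. For $\mathcal C=\widehat{\mathcal A}$ these are the usual notions. By (C1) and (C2), smoothness is preserved by finite colimits of small categories.

**Walls and exits.**

**Definition 1.1.1.** Let $m\ge2$. An *$m$-gon* is a small category $\mathcal P$ with functors $r_i\colon\mathcal P\to\mathcal E_i$, $i\in\mathbb Z/m$, called *exits*, such that:

1. Each $r_i$ has fully faithful left and right adjoints, and ${}^*r_i$ has the same image as $r_{i-1}^*$. This image $\mathcal B_i$ is called a *wall*.
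2. We have $r_i(\mathcal B_j)=0$ unless $j\in\{i,i+1\}$.

We picture a disc with sides $\mathcal B_1,\mathcal E_1,\mathcal B_2,\mathcal E_2,\dots$ in this cyclic order. The exit $r_i$ restricts to equivalences $\mathcal B_i\simeq\mathcal E_i\simeq\mathcal B_{i+1}$.

These axioms rephrase the definition of a schober on the $m$-spider in [CHQ, §4]. They describe the categories $S_{m-1}(F)$ with $F$ spherical, the $\mathcal E_i$ being copies of the category of nearby cycles. The *nonsingular square* is a category $\mathcal B$ with two identity exits. The *nonsingular triangle* is $\operatorname{Fun}(\Delta^1,\mathcal B)$ with exits target, source and cone.

**Lemma 1.1.2.** Let $\mathcal P$ be an $m$-gon and $\mathcal P'$ an $n$-gon, with $\mathcal E_m=\mathcal E'_n=\mathcal E$. Let $\mathcal Q=\mathcal P\times_{\mathcal E}\mathcal P'$, with projections $p,p'$.

(a) *Gluing along exits.* $\mathcal Q$ is a polygon with exits $r_1p,\dots,r_{m-1}p,r'_1p',\dots,r'_{n-1}p'$. Its walls are $\mathcal B_m\times_{\mathcal E}\mathcal B'_1$, $\mathcal B_1\times_{\mathcal E}\mathcal B'_n$, and the other walls of $\mathcal P,\mathcal P'$ extended by zero.

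(b) *Gluing along walls.* The functors ${}^*p,{}^*p'$ are fully faithful and exhibit $\mathcal Q$ as the pushout of $\mathcal P,\mathcal P'$ along $\mathcal B_m\simeq\mathcal B'_n$. The walls of $\mathcal Q$ are the images of the remaining walls. Its exits are $r'_{n-1}$ glued to $r_m$, $r_{m-1}$ glued to $r'_n$, and the other exits extended by zero.

(c) For $y\in\mathcal P'$ and $x\in\mathcal P$, the exit $r'_{n-1}p'$ induces an isomorphism on $\operatorname{Hom}({}^*p'y,{}^*px)$.

*Proof:* We have ${}^*p(x)=(x,{}^*r'_nr_mx)$ and $p^*(x)=(x,(r'_n)^*r_mx)$, and likewise for $p'$. These functors are fully faithful. Composing them with the adjoints of the exits gives (a) and the description of walls and exits in (b).

By (C1), the pushout of the Ind-completions is $\widehat{\mathcal P}\times_{\widehat{\mathcal E}}\widehat{\mathcal P}'$. The objects of $\mathcal Q$ are compact in it, and the images of ${}^*p,{}^*p'$ generate it. This proves (b). Part (c) holds because $p'\,{}^*px$ lies in $\mathcal B'_n$, the image of $(r'_{n-1})^*$. ∎

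**Lemma 1.1.3.** Any partition of the exits of a polygon into two nonempty cyclic intervals comes from a decomposition as in Lemma 1.1.2.

*Proof:* For an interval of length one, split off a nonsingular square. For a longer interval it suffices, by induction, to split off a nonsingular triangle carrying $r_1,r_2$, where $m\ge3$.

Put $w_1={}^*r_1$ and $w_2=r_1^*$, and identify $\mathcal E_2$ with $\mathcal E_1$ so that $r_2w_2=\mathrm{Id}$. The category $\operatorname{Ker}r_1$ contains $\mathcal B_3,\dots,\mathcal B_m$. On it, the left adjoint of $r_2$ is $\operatorname{Cone}(w_1\to w_2)$, and the right adjoint of $r_m$ is $\operatorname{Fib}(w_1\to w_2)$ composed with an equivalence. Hence $r_2,\dots,r_m$ make $\operatorname{Ker}r_1$ an $(m-1)$-gon.

Now $\mathcal P$ has a semiorthogonal decomposition into $\mathcal B_2$ and $\operatorname{Ker}r_1$, with $\operatorname{Hom}(w_2e,x)=\operatorname{Hom}(e,r_2x)$. By [DKSS, §2.2] it is the category of triples $(e,x,e\to r_2x[1])$. This is the required fiber product. ∎

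### 1.2. Surfaces with boundary

**Restriction to the boundary.** Let $V$ be a compact oriented surface without closed components. An *arc system* $\delta$ is a finite set of disjoint arcs with ends on $\partial V$ which cut $V$ into discs, each having at least two sides in $\delta$. Parallel arcs are allowed.

**Definition 1.2.1.** A *schober on $(V,\delta)$* assigns a polygon to each disc, with walls at the sides in $\delta$ and exits at the sides in $\partial V$. To each arc $a$ it assigns a category $\mathcal B_a$, identified with the two walls at $a$. Its *Fukaya category* $\mathcal W(V)$ is the colimit of the Ind-completions of these categories.

By (C1), $\mathcal W(V)$ is the category of global sections over the dual ribbon graph, as in [Ch1, CHQ].

The exits, together with the categories $\mathcal B_a$ placed at the ends of the arcs, form a diagram of equivalences. This is a local system of categories on $\partial V$. Let $\mathcal W(\partial V)$ be the colimit of its Ind-completion. The functors $(r_i)\colon\mathcal P\to\bigoplus\mathcal E_i$ and the diagonals $\mathcal B_a\to\mathcal B_a\oplus\mathcal B_a$ induce a strongly continuous functor
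$$\rho\colon\mathcal W(V)\longrightarrow\mathcal W(\partial V),$$
the analog of Viterbo restriction.

**The universal cover.** Let $V$ be connected, with $G=\pi_1V$. The dual graph of the universal cover is a tree, and each boundary line follows a geodesic in it. Let $\mathcal L$ be the colimit of the small categories over this tree, so that $\mathcal W(V)=\widehat{\mathcal L}_{hG}$.

By Lemma 1.1.2(b), each finite connected union $\Pi$ of discs carries a polygon, and $\mathcal L$ is the union of these full subcategories. We say that their objects are *supported on* $\Pi$. The exits along a boundary line $\ell$ glue to a functor $r_\ell\colon\mathcal L\to\mathcal E_\ell$. Lemma 1.1.2(c) now reads as follows.

**Lemma 1.2.2.** Let $y,x\in\mathcal L$ be supported on opposite sides of an arc $a$. Let $\ell$ be the oriented boundary line which passes through an end of $a$ from the side of $y$ to the side of $x$. Then $r_\ell$ induces an isomorphism
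$$\operatorname{Hom}(y,x)\simeq\operatorname{Hom}(r_\ell y,r_\ell x).\qquad∎$$

Objects of $\mathcal B_a$ count as supported on either side of $a$.

Number the arcs $a_n$ ending on $\ell$ along its orientation. Let $w_n\colon\mathcal E_\ell\to\mathcal L$ be the embedding of $\mathcal B_{a_n}$, normalized by $r_\ell w_n=\mathrm{Id}$. On Ind-completions we obtain transformations $w_n\to r_\ell^*$ and $w_n^*\to r_\ell$. By Lemma 1.2.2, for $n\le n'$ the space of transformations $w_n\to w_{n'}$ over $r_\ell^*$ is contractible. The same lemma, applied to compact objects, gives
$$r_\ell^*=\operatorname*{colim}_{n\to+\infty}w_n,\qquad r_\ell=\operatorname*{colim}_{n\to-\infty}w_n^*.\tag{1.2.3}$$

The adjunction $(\rho,\rho^*)$ arises from the $G$-equivariant adjunction between $\widehat{\mathcal L}$ and $\bigoplus_\ell\widehat{\mathcal E}_\ell$ by taking invariants, or equivalently coinvariants. So the structure functors $\pi\colon\widehat{\mathcal L}\to\mathcal W(V)$ and $\pi_0\colon\widehat{\mathcal E}_\ell\to\mathcal W(\partial V)$ satisfy
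$$\rho^*\pi_0=\pi r_\ell^*,\qquad\pi_0^*\rho=r_\ell\pi^*.\tag{1.2.4}$$

**Proposition 1.2.5.** If $V$ is not an annulus, then $\rho$ is a localization.

*Proof:* The stabilizers of distinct lines $\ell,\ell'$ intersect trivially. The stabilizer of $\ell$ has finitely many orbits on the arcs $a_n$, so only finitely many arcs join $\ell$ to $\ell'$. Hence (1.2.3) gives $r_{\ell'}r_\ell^*=0$ and $r_\ell r_\ell^*=\mathrm{Id}$. ∎

### 1.3. Schobers on closed surfaces

**The definition.** Let $X$ be a connected compact oriented surface. Let $\gamma$ be a finite union of disjoint non-contractible simple closed curves, nonempty if $X$ is closed. Let $V$ be $X$ cut along $\gamma$.

**Definition 1.3.1.** A *presentation* of a schober $\mathfrak S$ on $X$ consists of $\gamma$, a schober on $(V,\delta)$ for some $\delta$, and an identification of the two local systems induced on $\gamma$. We put
$$\operatorname{Fuk}(X;\mathfrak S)=\operatorname{Eq}\bigl(\rho_+,\rho_-\colon\mathcal W(V)\rightrightarrows\mathcal W(\gamma)\bigr),$$
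where $\rho_\pm$ are the restrictions to the two sides of $\gamma$.

We regard presentations as defining the same schober if they are related by isotopies and by the following moves.

- **(M1)** Erase an arc separating two different discs, and glue the polygons along walls.
- **(M2)** Let $V'$ be $V$ glued back along a component $c$ of $\gamma$. Suppose that the arcs of $\delta$ match across $c$ to form an arc system $\delta'$ on $V'$. Erase $c$, and glue the polygons along exits.

These moves are even allowed to merge singular points. We call $\mathfrak S$ *smooth*, or *proper*, if all its polygons are. The moves preserve both properties: a glued polygon is both a pushout and a fiber product of its pieces, and each piece is both a full subcategory and a quotient of it.

**Examples 1.3.2.** (a) The usual monodromy description of a schober, cf. [KS], gives a presentation. Glue pairs of walls of nonsingular polygons by autoequivalences $\alpha_i,\beta_i$ of a category $\mathcal B$, and insert squares $S_1(F_j)$. Going around $S_{m-1}(F)$ through the equivalences $\mathcal B_i\simeq\mathcal B_{i+1}$ gives $T[m-2]$, where $T$ is the cone of the counit on nearby cycles. The identification along a separating curve is thus an isomorphism
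$$\textstyle\prod_i[\alpha_i,\beta_i]\prod_jT_j\simeq[2\chi(X)].$$

(b) Suppose that some arcs of $\delta$ join into a closed curve $c$. A section $b$ of the local system of walls along $c$ gives an object of $\operatorname{Fuk}(X;\mathfrak S)$. So does a section $b'$ along $\gamma$, through the right adjoint of restriction to $\mathcal W(\gamma)$. By adjunction, $\operatorname{Hom}(b,b')=\bigoplus_{x\in c\cap\gamma}\operatorname{Hom}(b_x,b'_x)$, as expected of a Floer complex.

**Proposition 1.3.3.** If $X$ is closed of genus at least $2$, every schober has a presentation in which $\gamma$ is any prescribed non-contractible simple closed curve. If $X$ has boundary, every schober has a presentation with $\gamma=\emptyset$.

*Proof:* By Lemma 1.1.3, we can add arcs to $\delta$. Any two arc systems on $V$ are related by isotopies and by adding and erasing arcs. This is clear for an annulus, and follows otherwise from the connectedness of triangulations under flips [Ha]. So $\delta$ can be changed at will.

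To add a curve $c$ to $\gamma$, remove its bigons with $\delta$ by an isotopy and split the polygons along it by Lemma 1.1.3. To erase $c$, when $V'$ has no closed component, choose $\delta'$ without bigons with $c$ and replace $\delta$ by the induced system. It remains to recall that the complex of curves is connected in genus at least $2$ [FM, Ch. 4]. ∎

### 1.4. Descent

**Theorem 1.4.1.** The moves (M1) and (M2) induce equivalences of the categories $\operatorname{Fuk}(X;\mathfrak S)$, compatible with restriction to $\partial X$.

*Proof:* The move (M1) computes a colimit in two stages. For (M2), the projections from the fiber products define a functor
$$\mathcal W(V')\longrightarrow\operatorname{Eq}\bigl(\mathcal W(V)\rightrightarrows\mathcal W(c)\bigr)$$
compatible with restriction to $\partial V'$. We must show that it is an equivalence.

We may take $V'$ connected. The lifts $\ell$ of $c$ cut its universal cover into *regions* $U$, each with its category $\mathcal L_U$. Let $\mathcal S$ be the category of families $s_U\in\widehat{\mathcal L}_U$ together with identifications of the two restrictions $s_\ell$ along each $\ell$. Our functor is obtained from an equivariant functor $\widehat{\mathcal L}'\to\mathcal S$ by taking $\pi_1V'$-invariants. We prove that the latter is an equivalence.

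Every disc has at least two walls, so $c$ and $\delta'$ form no bigons. Hence an arc of $\delta'$ crosses each $\ell$ at most once, and an arc or a disc of $\delta'$ meets each region in a connected set. If $x\in\mathcal S$ has finitely many nonzero components, then
$$\operatorname{Hom}(x,s)=\operatorname{Fib}\Bigl(\bigoplus_U\operatorname{Hom}(x_U,s_U)\to\bigoplus_\ell\operatorname{Hom}(x_\ell,s_\ell)\Bigr).\tag{1.4.2}$$
In particular, objects of $\mathcal L'$ are compact in $\mathcal S$.

*Step 1: full faithfulness.* It suffices to consider objects $y,x$ supported on single discs of $\delta'$. If the discs coincide, (1.4.2) is the formula for morphisms in the fiber product.

Otherwise choose an arc $a$ separating the discs. Let $\lambda$ be the boundary line of the cover passing through an end of $a$ from the side of $y$ to that of $x$. Only the regions and lines meeting $a$ contribute to (1.4.2). They form a chain $U_0,\ell_1,U_1,\dots,\ell_n,U_n$, which we order towards $\lambda$.

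By Lemma 1.2.2, the term of $U_i$ maps isomorphically to that of $\ell_{i+1}$ for $i<n$, and the term of $U_n$ is $\operatorname{Hom}(r_\lambda y,r_\lambda x)$. So the fiber is $\operatorname{Hom}(r_\lambda y,r_\lambda x)$. By the same lemma, this is $\operatorname{Hom}_{\mathcal L'}(y,x)$.

*Step 2: half-arcs.* Let $s\in\mathcal S$ be right orthogonal to $\mathcal L'$. Fix a lift $\ell$ and one of its sides $H$. For a family $x$ defined on $H$, put
$$D(x)=\operatorname{Fib}\bigl(\operatorname{Hom}(x,s|_H)\to\operatorname{Hom}(x_\ell,s_\ell)\bigr).$$
Number the arcs $a_n$ crossing $\ell$ along the boundary orientation of $H$. An object $b\in\mathcal E_\ell$ extends to an object $h_n$ carried by the half-arc $a_n\cap H$. We claim that $D(h_n)=0$.

The part in $H$ of the disc between $a_n$ and $a_{n+1}$ carries a polygon in which the two half-arcs are consecutive walls. So the identity of $b$ lifts to a map $h_n\to h_{n+1}$. Its cone vanishes on $\ell$, and extends by zero to an object of $\mathcal L'$. Thus $D(h_{n+1})\to D(h_n)$ is an isomorphism. It now suffices to show that $\operatorname{colim}_{n\to-\infty}D(h_n)=0$.

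For $U\subset H$, let $\ell_U$ be the line bounding $U$ on the side of $\ell$. Filter (1.4.2) by the distance from $\ell$. Arcs cross a bounded number of regions, so this gives a natural filtration of $D(h_n)$ of bounded length. Its quotients are direct sums of the modules
$$D_U(h_n)=\operatorname{Fib}\bigl(\operatorname{Hom}((h_n)_U,s_U)\to\operatorname{Hom}((h_n)_{\ell_U},r_{\ell_U}s_U)\bigr).$$
For fixed $U$, their colimit over $n$ is a colimit-preserving functor of $s_U$. To show that this functor vanishes we may assume $s_U\in\mathcal L_U$.

Disjoint arcs cross $\ell$ and $\ell_U$ in the same order. Hence for $n\ll0$ the arc $a_n$ either misses $U$ or precedes the support of $s_U$ along $\ell_U$. In both cases $D_U(h_n)=0$, by Lemma 1.2.2. The claim follows.

*Step 3: generation.* Let $x$ be supported on one disc of a region $U$, and let $P$ be the disc of $\delta'$ containing it. Across each adjacent lift $\ell$, continue $r_\ell x$ along a half-arc lying on the boundary of $P$. This gives an object $\tilde x$ of the polygon of $P$. By Step 2, the map $\operatorname{Hom}(\tilde x,s)\to\operatorname{Hom}(x,s_U)$ is an isomorphism. Its source is zero. Such objects $x$ generate $\widehat{\mathcal L}_U$, so $s=0$. ∎

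## 2. Surfaces of genus at least two

In this chapter we compare the two sides of a separating curve. They induce opposite orientations on it, so their infinite-dimensional contributions are complementary. The same mechanism makes the Čech cohomology of $\mathbb P^1$ finite-dimensional.

### 2.1. The main result

**Hypercohomology.** Let $E$ be an accessible localizing invariant of small categories. By [Ef], it extends canonically to dualizable categories, sending each localization with its kernel to a fiber sequence.

Let $\mathbb H(V;E)$ and $\mathbb H(\gamma;E)$ be the colimits of $E$ applied to the diagrams defining $\mathcal W(V)$ and $\mathcal W(\gamma)$. Put
$$\mathbb H(X;E(\mathfrak S))=\operatorname{Eq}\bigl(\mathbb H(V;E)\rightrightarrows\mathbb H(\gamma;E)\bigr).$$
A polygon decategorifies to the cohomology of its disc relative to the walls, see [DKSS, Introduction]. So this is the cellular complex computing the hypercohomology of the decategorified schober. By additivity, $E$ sends both squares of Lemma 1.1.2 to Cartesian squares. Hence $\mathbb H(X;E(\mathfrak S))$ is invariant under the moves.

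**Theorem 2.1.1.** Let $X$ be closed of genus at least $2$, let $\mathfrak S$ be a schober on $X$, and put $\mathcal C=\operatorname{Fuk}(X;\mathfrak S)$.

(a) $\mathcal C$ is dualizable.

(b) If $\mathfrak S$ is smooth, so is $\mathcal C$.

(c) If $\mathfrak S$ is proper, so is $\mathcal C$.

(d) For every $E$ as above, $E(\mathcal C)\simeq\mathbb H(X;E(\mathfrak S))$.

(e) A $d$-Calabi–Yau structure on a smooth $\mathfrak S$ (see §2.5) induces one on $\mathcal C$.

**Reduction to a fiber product.** By Proposition 1.3.3 and Theorem 1.4.1, we may take $\gamma$ connected and separating. Write $X=V_+\cup_\gamma V_-$ and orient $\gamma$ as $\partial V_+$. Then
$$\mathcal C=\mathcal W_+\times_{\mathcal W_0}\mathcal W_-,\qquad\mathcal W_\pm=\mathcal W(V_\pm),\quad\mathcal W_0=\mathcal W(\gamma).$$
Let $j_\alpha\colon\mathcal C\to\mathcal W_\alpha$ be the projections. By Proposition 1.2.5 the functors $\rho_\pm$ are localizations, so $j_-^*x=(\rho_+^*\rho_-x,x)$, and symmetrically for $j_+^*$. Thus the $j_\alpha$ are localizations, and
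$$j_+j_-^*=\rho_+^*\rho_-,\qquad\mathrm{Id}_{\mathcal C}=j_+^*j_+\times_{j_0^*j_0}j_-^*j_-.\tag{2.1.2}$$

*Proof of Theorem 2.1.1(a):* The category of diagrams $(x_+,x_-,\rho_+x_+\to x_0\leftarrow\rho_-x_-)$ is compactly generated and contains $\mathcal C$. The functor $j_+^*x_+\times_{j_0^*x_0}j_-^*x_-$ is a retraction onto $\mathcal C$. ∎

### 2.2. Smoothness

**Lemma 2.2.1.** Let $\mathfrak S$ be smooth, and put $M=\rho_+^*\rho_-$.

(a) $M$ is compact in $\operatorname{Fun}(\mathcal W_-,\mathcal W_+)$.

(b) If $\rho_+N\rho_-^*=0$, then $\operatorname{Hom}(M,N)=0$.

*Proof:* Let $\ell$ be a lift of $\gamma$ to the universal cover of $X$, and let $g$ be the positive generator of its stabilizer $\mathbb Z$. We use the notation of §1.2 for the two adjacent regions, with signs $\pm$. By (C1), $\mathrm{Id}_{\mathcal W_0}=(\pi_0\pi_0^*)_{h\mathbb Z}$. Hence (1.2.4) gives
$$M=(\pi_+r_+^*r_-\pi_-^*)_{h\mathbb Z}.$$

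Choose an arc $a^\pm$ ending on $\ell$ in each region, and let $w_n^\pm$ be the embedding of the wall $g^na^\pm$. The regions orient $\ell$ in opposite ways. So (1.2.3) gives, equivariantly,
$$r_+^*r_-=\operatorname*{colim}_{n\to+\infty}w_n^+(w_n^-)^*.$$
The functors $F_n=\pi_+w_n^+(w_n^-)^*\pi_-^*$ are all identified with $F_0$ by $g$, and the transition maps become one endomorphism $t$ of $F_0$. Thus $M$ is a colimit over the quotient category $(\mathbb Z,\le)/\mathbb Z=B\mathbb N$, that is,
$$M=\operatorname{Cone}(1-t\colon F_0\to F_0).$$
The category $\mathcal E_\ell$ is smooth, so $F_0$ is compact by (C2). This proves (a).

For (b), we compute the telescope of $t$ on $\operatorname{Hom}(F_0,N)$. By (C2), (1.2.3) and (1.2.4), it is
$$\operatorname*{colim}_{n\to-\infty}\operatorname{Hom}\bigl(\mathrm{Id},(w_n^+)^*\pi_+^*N\pi_-w_n^-\bigr)=\operatorname{Hom}(\mathrm{Id},r_+\pi_+^*N\pi_-r_-^*)=\operatorname{Hom}(\mathrm{Id},\pi_0^*\rho_+N\rho_-^*\pi_0)=0.$$
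So $t$ is locally nilpotent on cohomology, and $1-t$ is invertible. ∎

*Proof of Theorem 2.1.1(b):* By (2.1.2) and (C2), $\operatorname{Hom}(\mathrm{Id}_{\mathcal C},N)$ is a finite limit of the modules $\operatorname{Hom}(j_\alpha j_\beta^*,j_\alpha Nj_\beta^*)$. It suffices to show that each $j_\alpha j_\beta^*$ is compact.

The $\mathcal W_\alpha$ are finite colimits of smooth categories, so their identity functors are compact. By (C2), so are $\rho_\pm$ and $\rho_\pm^*$. The two remaining cases are Lemma 2.2.1(a) and its counterpart with the signs exchanged. ∎

### 2.3. Properness

**Working modulo perfect modules.** For a dualizable category $\mathcal D$, the colimit functor $\operatorname{Ind}\mathcal D\to\mathcal D$ has a left adjoint $\hat y$. A functor between dualizable categories is strongly continuous exactly when it commutes with $\hat y$ [Ef]. Put $\operatorname{Calk}=\operatorname{Mod}_R/\operatorname{Perf}_R$. For $f\colon\mathcal D\to\operatorname{Mod}_R$, let $f^\natural$ be the composite
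$$\mathcal D\xrightarrow{\hat y}\operatorname{Ind}\mathcal D\longrightarrow\operatorname{Ind}\operatorname{Mod}_R\longrightarrow\operatorname{Ind}\operatorname{Calk}.$$

This construction is exact in $f$ and commutes with precomposition by strongly continuous functors. For compact $x$, the object $f^\natural(x)$ is the class of $f(x)$. If $f^\natural=0$, then $\operatorname{Ind}(f)\hat y$ takes values in $\operatorname{Ind}\operatorname{Perf}_R$, the image of $\hat y$. In that case $f$ commutes with $\hat y$ and is strongly continuous.

**The two ends of a circle.** The unit of $(\rho,\rho^*)$ gives a map $\theta\colon\operatorname{tr}(N)\to\operatorname{tr}(\rho N\rho^*)$. For $N=\operatorname{Hom}(y,-)\otimes x$ with $x,y$ compact, this is the map $\operatorname{Hom}(y,x)\to\operatorname{Hom}(\rho y,\rho x)$.

**Lemma 2.3.1.** A local system of proper categories on an oriented circle $\gamma$ determines a decomposition $\operatorname{tr}^\natural_{\mathcal W(\gamma)}=h_+\oplus h_-$. Reversing the orientation exchanges the summands. Suppose that the local system comes from a proper schober on a connected surface $V$ with $\partial V=\gamma$. Then $\theta^\natural$ is an isomorphism onto the summand $h_+(\rho N\rho^*)$, naturally in $N$.

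*Proof:* Put $G=\pi_1V$ and $\mathcal Q=\prod_G\operatorname{Perf}_R/\bigoplus_G\operatorname{Perf}_R$. A functor out of $\operatorname{End}(\mathcal W(V))$ is the same as a $G\times G$-invariant functor out of $\mathcal L^{\mathrm{op}}\otimes\mathcal L$. In these terms $\operatorname{tr}^\natural$ is the composite of the equivariant functor
$$A\colon\mathcal L^{\mathrm{op}}\otimes\mathcal L\to\mathcal Q,\qquad A(y,x)=(\operatorname{Hom}(y,gx))_{g\in G},$$
with the direct sum $\mathcal Q\to\operatorname{Calk}$. Replacing $\mathcal L$ by $\bigoplus_\ell\mathcal E_\ell$ gives a functor $B$ which describes $\operatorname{tr}^\natural_{\mathcal W(\gamma)}$ in the same way.

Let $g_\ell$ be the positive generator of the stabilizer of $\ell$. Call the sets $\{g_\ell^{\pm n}h:n\ge0\}$ *positive* and *negative rays*. A positive and a negative ray have finite intersection, since $g_\ell^a=g_{\ell'}^{-b}$ is impossible for $a,b>0$. Let $\mathcal Q_\pm\subset\mathcal Q$ consist of the families supported on finitely many rays of the given sign. These subcategories are invariant and mutually orthogonal.

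For $y\in\mathcal E_\ell$ and $x\in\mathcal E_{\ell'}$, the family $B(y,x)$ is supported on the coset $\{g:g\ell'=\ell\}$. So $B$ takes values in $\mathcal Q_+\times\mathcal Q_-$ and splits equivariantly as $B_+\oplus B_-$. This defines $h_\pm$. Since $G$ is transitive on lines, the splitting is induced from a single line. There it divides $\bigoplus_n\operatorname{Hom}(y,g_\ell^nx)$ into the parts $n\ge0$ and $n<0$. This description involves only the oriented local system, and makes sense without $V$.

It remains to prove that $A(y,x)\to B_+(ry,rx)$ is an isomorphism, where $r=(r_\ell)$. Then $A$ takes values in $\mathcal Q_+$, and its map to $B_-$ is canonically zero.

Let $y,x$ be supported on $\Pi,\Pi'$. For all but finitely many $g$, the sets $\Pi$ and $g\Pi'$ lie on opposite sides of an arc $a$. The component of $B_+(ry,rx)$ at such a $g$ is the sum of $\operatorname{Hom}(r_\ell y,r_\ell gx)$ over the lines along which $\Pi$ precedes $g\Pi'$. The only possible line is the one through an end of $a$ specified in Lemma 1.2.2. That lemma finishes the proof. ∎

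*Proof of Theorem 2.1.1(c):* By (2.1.2) and cyclicity of the trace,
$$\operatorname{tr}(N)=\operatorname{Fib}\bigl(\operatorname{tr}(j_+Nj_+^*)\oplus\operatorname{tr}(j_-Nj_-^*)\xrightarrow{\theta_+-\theta_-}\operatorname{tr}(j_0Nj_0^*)\bigr).$$
Apply $\natural$, using (C2). By Lemma 2.3.1, $\theta_+^\natural$ is an isomorphism onto $h_+$, and $\theta_-^\natural$ is an isomorphism onto $h_-$. So $\operatorname{tr}^\natural=0$. ∎

### 2.4. Localizing invariants

The map $\mathbb H(V;E)\to E(\mathcal W(V))$ is not an isomorphism in general. Its cofiber is a Nil term of the kind studied by Waldhausen [Wa]. We show that these terms cancel on a closed surface.

*Proof of Theorem 2.1.1(d):* The localizations $j_-$ and $\rho_+$ have the same kernel. Therefore
$$E(\mathcal C)=E(\mathcal W_+)\times_{E(\mathcal W_0)}E(\mathcal W_-).$$
After adding parallel arcs and sliding their ends, we may assume that both sides induce the same subdivision of $\gamma$.

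*Step 1: the Nil terms.* Each $\mathcal W_\alpha$ is the colimit of a diagram over a graph. This diagram consists of fully faithful functors $w_h\colon D_e\to D_v$, one for each half-edge $h=(e,v)$. Its lax colimit has a semiorthogonal decomposition into $\bigoplus D_e$ and $\bigoplus D_v$, with $\operatorname{Hom}(b,x)=\bigoplus_{h=(e,v)}\operatorname{Hom}(w_hb,x)$ for $b\in D_e$ and $x\in D_v$.

The colimit is the quotient of the lax colimit by the thick subcategory $\mathcal N$ generated by the objects $c_h(b)=\operatorname{Cone}(b\to w_hb)$. By additivity and localization, the cofiber of $\operatorname{colim}E(D)\to E(\operatorname{colim}D)$ is naturally $\bar E(\mathcal N)[1]$, where
$$\bar E(\mathcal N)=\operatorname{Cone}\Bigl(\bigoplus_hE(D_e)\xrightarrow{(c_h)}E(\mathcal N)\Bigr).$$
We must prove that $\bar E(\mathcal N(V_+))\oplus\bar E(\mathcal N(V_-))\to\bar E(\mathcal N(\gamma))$ is an isomorphism.

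*Step 2: morphisms.* Work on universal covers, and let $\bar h$ be the half-edge opposite to $h$. Expanding the cones shows that each $c_h$ is fully faithful. For $h'\ne h$ it gives
$$\operatorname{Hom}(c_hb,c_{h'}b')=\operatorname{Hom}(w_{\bar h}b,w_{h'}b')[-1]\tag{2.4.1}$$
if $h'$ and $\bar h$ are distinct half-edges at the same vertex, and zero otherwise.

On $\gamma$, each end $x$ of an arc has two half-edges. They give functors $c_x^+$ and $c_x^-$, for the segments before and after $x$. By (2.4.1), $c_x^+$ maps only to itself and to $c^+$ at the next end. Similarly, $c_x^-$ maps only to itself and to $c^-$ at the previous end. Hence $\mathcal N(\gamma)=\mathcal N_+\oplus\mathcal N_-$.

On $V_+$, a half-edge is an arc together with an adjacent disc. Label it by the end $x$ of the arc at which the boundary leaves the disc. Then $c_x$ maps only to itself and to $c$ at the next end on the same line. Restriction to $\gamma$ sends $c_x$ to $c_x^+\oplus c_{x'}^-$, where $x'$ is the other end of the arc. An exit induces an isomorphism on morphisms from the preceding wall to the following one. So (2.4.1) shows that $\mathcal N(V_+)\to\mathcal N_+$ is an equivalence.

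*Step 3: the other component.* Fix a line $\ell$. Then $\mathcal N(V_+)$ is the category of $\mathbb Z$-coinvariants of the category generated by the $c_x$ with $x\in\ell$. For $\ell'\ne\ell$, let $\mathcal N_{\ell'}$ be generated by the $c_{x'}^-$, where $x'\in\ell'$ runs over the ends of arcs from $\ell$ to $\ell'$. The functor $\mathcal N(V_+)\to\mathcal N_-$ factors through $(\bigoplus_{\ell'}\mathcal N_{\ell'})_{h\mathbb Z}$, compatibly with the generators.

Only finitely many arcs join $\ell$ to $\ell'$. So the images of the $c_{x'}^-$ form a finite semiorthogonal decomposition of $\mathcal N_{\ell'}$. Moreover, $\mathbb Z$ permutes the lines $\ell'$ freely. Hence $\bar E$ of the intermediate category vanishes.

Thus $\bar E(\mathcal N(V_+))$ maps isomorphically onto the summand $\bar E(\mathcal N_+)$. By symmetry, $\bar E(\mathcal N(V_-))$ maps isomorphically onto $\bar E(\mathcal N_-)$. ∎

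### 2.5. Calabi–Yau structures

Let $\mathcal D$ be smooth. A class $\eta\in HC^-_d(\mathcal D)$ has an image in $HH(\mathcal D)=\operatorname{tr}(\mathrm{Id})$, and so gives maps
$$\eta_N\colon\operatorname{Hom}(\mathrm{Id},N)\to\operatorname{tr}(N)[-d].$$
It is a *$d$-Calabi–Yau structure* if all the $\eta_N$ are isomorphisms.

Keep the presentation of §2.1. A *$d$-Calabi–Yau structure on $\mathfrak S$* is a class $\eta\in\pi_d\mathbb H(X;HC^-(\mathfrak S))$ with nondegenerate local components. This means that it induces a $(d-1)$-Calabi–Yau structure on each $\mathcal B_a$, and a relative left $d$-Calabi–Yau structure on $\bigoplus_i\mathcal B_i\to\mathcal P$ for each polygon. Such structures glue along pushouts [BD, Ch2], so $\eta$ induces Calabi–Yau structures on $\mathcal W_\pm$.

*Proof of Theorem 2.1.1(e):* By part (d), $\eta$ is a class in $HC_d^-(\mathcal C)$. By (2.1.2), it suffices to check that $\eta_N$ is an isomorphism for $N=j_\alpha^*N'j_\beta$.

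If $\alpha=\beta=\pm$, then $\eta_N$ is the corresponding map for $N'\in\operatorname{End}(\mathcal W_\pm)$, because $j_\pm$ is a localization. The cases with an index $0$ are special cases of this one.

By symmetry, only $(\alpha,\beta)=(+,-)$ remains. The functor $\rho_+^*\rho_+N'\rho_-^*\rho_-$ falls under the case $(0,0)$. Replacing $N'$ by the fiber of its map to this functor, we may assume $\rho_+N'\rho_-^*=0$. The source of $\eta_N$ is then $\operatorname{Hom}(M,N')$, which vanishes by Lemma 2.2.1(b). The target is $\operatorname{tr}(\rho_+N'\rho_-^*)[-d]=0$. ∎

## 3. Filling a puncture

### 3.1. Positive genus

Let $X$ be closed of genus at least $1$, and choose a presentation of a schober $\mathfrak S$. By doubling an arc we create a nonsingular square, with category $\mathcal B$. Let $X^\circ$ be the complement of a small open disc in this square. Let $\mathfrak S^\circ$ be the restriction of $\mathfrak S$ to $X^\circ$; an explicit presentation appears below. By Theorem 1.4.1, its Fukaya category is the usual $\mathcal W(X^\circ)$. Put
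$$\mathcal W_c(X^\circ)=\operatorname{Ker}\bigl(\rho\colon\mathcal W(X^\circ)\to\mathcal W(\partial X^\circ)\bigr).$$

**Theorem 3.1.1.** (a) There is a presentable $R[q]$-linear category whose fiber at $q=0$ is $\mathcal W_c(X^\circ)$ and whose fiber at $q=1$ is $\operatorname{Fuk}(X;\mathfrak S)$.

(b) There is a natural transformation $z\colon\mathrm{Id}\to[2]$ on $\mathcal W(X^\circ)$ whose cones on compact objects generate $\mathcal W_c(X^\circ)$. If $\mathfrak S$ is proper, then $\operatorname{Hom}(y,\operatorname{Cone}z_x)$ is perfect for all compact $x,y$.

*Proof:* *Step 1: the family.* Let $Q$ be the path algebra over $k$ of the quiver $0\rightleftarrows1$, with projective modules $P_0,P_1$. The sum $q$ of the two cycles of length $2$ is central. Each $\operatorname{Hom}(P_i,P_j)$ is a free $k[q]$-module on the shortest path.

The functor $r_i=\operatorname{Hom}(P_i,-)\colon\operatorname{Perf}Q\to\operatorname{Perf}k[q]$ has left adjoint $P_i\otimes-$ and right adjoint $P_{i+1}\otimes-$. So $\operatorname{Perf}Q$ is a $2$-gon. The shortest paths identify all four functors from walls to exits with the identity.

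Tensor our square over $k$ with $\operatorname{Perf}Q$, and all other categories of the presentation with $\operatorname{Perf}k[q]$. This gives an $R[q]$-linear schober $\mathfrak S_q$. Its fiber at $1$ is $\mathfrak S$, since $Q/(q-1)$ is a matrix algebra. Taking a fiber amounts to taking modules over an algebra, which commutes with limits and colimits. So for (a) it remains to identify $\operatorname{Fuk}(X;\mathfrak S_0)$, where $\mathfrak S_0$ is the fiber at $0$.

*Step 2: the punctured square.* Put $\Lambda=Q/q$. Apply $\operatorname{Fun}_{k[q]}(\operatorname{Perf}k,-)$ to the second tensor factors of $\mathfrak S_q$. This operation sends $\operatorname{Perf}k[q]$ to $\operatorname{Perf}k$ and $\operatorname{Perf}Q$ to $D^b(\Lambda)$. We get a schober $\mathfrak S^\flat$ with square $\mathcal B\otimes D^b(\Lambda)$, equal to $\mathfrak S$ elsewhere. It contains $\mathfrak S_0$, whose square is $\mathcal B\otimes\operatorname{Perf}\Lambda$.

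The simple modules $S_i$ and the projective modules $\bar P_i$ of $\Lambda$ form exact triangles
$$S_1\to\bar P_0\to S_0,\qquad S_0\to\bar P_1\to S_1.$$
These define functors from two nonsingular triangles to $D^b(\Lambda)$. Gluing the triangles along the walls $S_0,S_1$ gives perfect modules over the path algebra of $0\rightleftarrows1$ with arrows of degree $1$. This is the Ext-algebra of $S_0\oplus S_1$, so the glued category is $D^b(\Lambda)$.

Each $r_i$ restricts to an exit of each triangle. The two remaining exits are the quotients by $\bar P_0$ and $\bar P_1$, and they bound a hole. After tensoring with $\mathcal B$, the two triangles therefore give a presentation of $\mathfrak S^\circ$. By Theorem 1.4.1,
$$\operatorname{Fuk}(X;\mathfrak S^\flat)\simeq\mathcal W(X^\circ).$$

Colimits commute with quotients. So restriction to the hole is induced by the quotient of $\mathcal W(V;\mathfrak S^\flat)$ by the image of $\mathcal W(V;\mathfrak S_0)$. This quotient is the Ind-completion of $\mathcal B\otimes(D^b(\Lambda)/\operatorname{Perf}\Lambda)$. The functor $\mathcal W(V;\mathfrak S_0)\to\mathcal W(V;\mathfrak S^\flat)$ is fully faithful by Lemma 1.2.2. Passing to equalizers gives $\operatorname{Fuk}(X;\mathfrak S_0)=\mathcal W_c(X^\circ)$, which proves (a).

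*Step 3: the class $z$.* There is a triangle $k\otimes^L_{k[q]}k\to k\to k[2]$ of $k$-bimodules over $k[q]$. As in [Pr], it defines a transformation $z\colon\mathrm{Id}\to[2]$ on $\operatorname{Fun}_{k[q]}(\operatorname{Perf}k,\mathcal D)$, functorially in $\mathcal D$. So $z$ acts on $\mathfrak S^\flat$, and hence on $\mathcal W(X^\circ)$.

On $M\in D^b(\Lambda)$ its cone is $(\Lambda\otimes^L_QM)[1]$, which is perfect. Thus $\rho$ kills all cones of $z$. On the other hand, $z$ vanishes on $k$ and on the $\bar P_i$, hence on generators of $\mathcal W(V;\mathfrak S_0)$. So $s[z^{-1}]=0$ for every $s\in\mathcal W_c(X^\circ)$. If such an $s$ is right orthogonal to the cones of $z$ on compact objects, then $z$ is invertible on $s$, and $s=0$. This proves generation.

Finally, let $\mathfrak S$ be proper. Since $\rho(\operatorname{Cone}z_x)=0$, Lemma 2.3.1 shows that $\operatorname{Hom}(y,\operatorname{Cone}z_x)$ vanishes in $\operatorname{Calk}$. It is therefore perfect. ∎

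**Example 3.1.2 (The torus).** Take constant coefficients $\operatorname{Perf}k$ and a single square. Then $\mathcal W(V;\mathfrak S_q)$ is the category of $k[x,y]$-modules, with $q=xy$. The equalizer glues the open sets $x\ne0$ and $y\ne0$. After completion at $q=0$, this is the construction of the Tate curve, in agreement with [LP].

Proposition 1.2.5 fails for the annulus, and the fiber at $q=1$ is merely the category of local systems on the torus. In genus $1$, it is the formal neighborhood of $q=0$ that plays the role of the Fukaya category.

**Corollary 3.1.3.** In the setting of §2.1, suppose that the schober on $V_+$ is obtained by puncturing a schober on a closed surface. For instance, it may be constant on a one-holed torus. Then $\operatorname{Fuk}(X;\mathfrak S)$ is compactly generated. If $\mathfrak S$ is smooth and proper, it is the derived category of a smooth and proper dg-algebra.

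*Proof:* By Theorem 3.1.1(b), $\operatorname{Ker}\rho_+$ is generated by compact objects $y$. Let $x\in\mathcal W_-$ be compact. By the localization theorem [N1], $\rho_-(x\oplus x[1])$ lifts to a compact object $x'\in\mathcal W_+$.

The objects $(y,0)$ and $(x',x\oplus x[1])$ are compact in $\mathcal C$. An object right orthogonal to the first kind has the form $j_-^*s$. Orthogonality to the second kind then forces $s=0$. The last claim follows from Theorem 2.1.1, since a smooth compactly generated category has a single compact generator. ∎

### 3.2. The sphere

Let $R=k$. As in Example 1.3.2(a), a schober on the sphere with two singular points is a pair of spherical functors $F_i\colon\mathcal A_i\to\mathcal B$ with an isomorphism $T_1T_2\simeq[4]$. Here $T_i=\operatorname{Cone}(F_iF_i^*\to\mathrm{Id})$. The punctured sphere is spanned by a segment joining the singular points. Its Fukaya category [Ch1] is
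$$\mathcal W=\widehat{\mathcal A}_1\times_{\widehat{\mathcal B}}\widehat{\mathcal A}_2.$$

Theorem 3.1.1(b) can fail here, even for a single object. Our example is in the spirit of the non-smoothable normal crossing varieties of [PP] and the non-periodic resolutions of [GP].

**Theorem 3.2.1.** Let $\operatorname{char}k\ne2$. There is such a schober, with $\mathcal A_1,\mathcal A_2,\mathcal B$ smooth and proper, and there are compact objects $Y,M\in\mathcal W$ with the following property. For every morphism $z\colon M\to M[2]$, the complex $\operatorname{Hom}(Y,\operatorname{Cone}z)$ is not perfect.

*Proof:* *Step 1: the schober.* Put $O=k[x,y]/(xy)$. Let $A$ be the $O$-algebra which is free as a module on four orthogonal idempotents $1_1,\dots,1_4$ and five arrows
$$a\colon1\to2,\quad b\colon2\to3,\quad c\colon3\to4,\quad e\colon1\to3,\quad f\colon1\to4,$$
with products
$$ba=xe,\qquad ce=yf,\qquad cb=0.$$
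It is associative because $xy=0$. The quotients $A_1=A/y$, $A_2=A/x$ and $B=A/(x,y)$ have finite global dimension.

Extend $A_1$ and $A_2$ to sheaves of algebras on $\mathbb P^1$. For this, let $e$, respectively $f$, span a copy of $\mathcal O(1)$, and let the other basis elements span copies of $\mathcal O$. Let $\mathcal A_i$ be the categories of perfect modules. They are glued from four copies of $\operatorname{Perf}\mathbb P^1$ by perfect bimodules, so they are smooth and proper. So is $\mathcal B=\operatorname{Perf}B$.

Let $F_i$ be restriction to the fiber at $0$. The cone of its unit is tensoring with $\mathcal O(-1)[1]$, and the cone of its counit is $[2]$. So the $F_i$ are spherical and $T_1T_2=[4]$.

The restriction $\mathcal W\to\widehat{\mathcal B}$ preserves limits and colimits. Let $Y$ be the image of $B$ under its left adjoint. Then $Y$ is compact, and $\operatorname{Hom}(Y,-)$ is the complex underlying this restriction.

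*Step 2: complexes of projectives.* Put $\mathcal W'=D(A_1)\times_{D(B)}D(A_2)$. Over $A_1$, $A_2$ and $B$, every complex of projectives is homotopy projective. We have $A=A_1\times_BA_2$, with surjective maps to $B$. Hence the functor from the dg-category $K(\operatorname{Proj}A)$ of complexes of projectives to $\mathcal W'$ is fully faithful.

It is also essentially surjective. Indeed, a homotopy equivalence over $B$ becomes an isomorphism after adding contractible complexes. These lift to the $A_i$, and Milnor patching [Mi, §2] applies.

The objects supported at $x=y=0$ form a full subcategory of both $\mathcal W$ and $\mathcal W'$. Its inclusion into $\mathcal W$ is strongly continuous, the right adjoint being local cohomology. So a compact object of $\mathcal W'$ with this support is compact in $\mathcal W$.

*Step 3: the object.* Let $P_1,\dots,P_4$ be the projective $A$-modules of the four idempotents. Put $P^n=\bigoplus_iP_i$ for $n\ge0$, and $P^n=0$ otherwise. Define
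$$d^n=\begin{pmatrix}u_n&0&0&0\\ a&-u_{n+1}&0&0\\ \mu_ne&b&u_n&0\\ \lambda_nf&0&c&-u_{n+1}\end{pmatrix}.$$
Here $\lambda_n=\lfloor n/2\rfloor$, and $(u_n,\mu_n)$ is $(x,0)$ for even $n$ and $(y,-1)$ for odd $n$. The only entries of $d^{n+1}d^n$ which do not vanish at once are
$$(x+\mu_{n+1}u_n+\mu_nu_{n+1})e,\qquad\bigl((\lambda_{n+1}-\lambda_n)u_n+\mu_ny\bigr)f.$$
Both vanish for each parity of $n$. So $P$ is a complex.

A bounded below complex of finitely generated projectives is compact in $K(\operatorname{Proj}A)$ if its dual is exact in sufficiently negative degrees [N2, Prop. 7.12]. This applies to $P$, which is filtered by four complexes $P_i\otimes_O(O\to O\to\cdots)$ with differentials alternating between $x$ and $y$, up to sign. Hence
$$M=\operatorname{Cone}\bigl((x+y)^2\colon P\to P\bigr)$$
is a compact object of $\mathcal W$.

*Step 4: failure of periodicity.* Let $J\subset A$ be the ideal generated by $x,y$ and the arrows. Write $M^n=\bigoplus_iP_i\otimes_kM_i^n$. The differential of $M$ vanishes modulo $J$.

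Suppose that $z\colon M\to M[2]$ is a chain map such that $\operatorname{Cone}(z)\otimes_AB$ has finite-dimensional cohomology. Since $B$ has finite global dimension, $\operatorname{Cone}(z)\otimes_AA/J$ has bounded cohomology. So $z$ induces isomorphisms $M_i^n\to M_i^{n+2}$ for $n\gg0$.

The space $J/J^2$ has a basis formed by the five arrows and the elements $x1_i,y1_i$. The coefficients of the differential in this basis are linear maps between the spaces $M_i^n$. Reducing $dz=zd$ modulo $J^2$ shows that the above isomorphisms commute with them. Denote the coefficients of $a,b,c,f$ by the same letters, and let $u$ be the sum of the coefficients of $x1_4$ and $y1_4$. Then
$$\tau_n=\operatorname{trace}\bigl((cba)^{-1}uuf\colon M_1^n\to M_1^n\bigr)$$
satisfies $\tau_{n+2}=\tau_n$ for $n\gg0$.

But modulo $J^2$, the differential of $M$ is $d^n\oplus(-d^{n+1})$. So $\tau_n=\lambda_n+\lambda_{n+1}=n$. This contradicts $\operatorname{char}k\ne2$. ∎
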